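\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Id}{{\rm Id}}

\begin{document}

\title[Bounded approximation in $H^\infty$]{The algebra of bounded holomorphic functions on the disk fails the bounded approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H^\infty$ does not have the bounded approximation property and that the disk algebra does not have the uniform approximation property. More precisely, for each $d$ there are $d$ functions in $H^\infty$ that can be nearly fixed by a finite rank operator only if its norm is at least $cd^{1/6}$. We regard $H^\infty$ as an algebra on a covering of an annulus and place different analytic martingales on different sheets. The main tool is an inequality for kernels of operators between algebras on ordered tori.
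\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's approximation problem was solved in the negative by Enflo \cite{E}, and Szankowski \cite{S} later showed that a space as natural as $B(\ell_2)$ is a counterexample. For the algebra $H^\infty$ of bounded holomorphic functions on the unit disk $\mathbb D$ the problem has stayed open since the 1970s, in each of its usual forms (see \cite{LT,P,C,Br}). These forms are as follows.

\begin{definition}
A Banach space $X$ has

(1) the \emph{approximation property} if $\Id_X$ is a limit of finite rank operators, uniformly on compact sets;

(2) the \emph{bounded approximation property} if these operators can be chosen with uniformly bounded norms;

(3) the \emph{uniform approximation property} if there are a number $\lambda$ and a function $r$ such that every $d$-dimensional subspace is fixed pointwise by an operator of norm at most $\lambda$ and rank at most $r(d)$.
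\end{definition}

The earlier results point in the positive direction. The disk algebra has a basis (Bochkarev \cite{Bo}), and $H^1$ has the uniform approximation property (Jones \cite{J}). The closest result on $H^\infty$ is due to Bourgain and Reinov \cite{BR}: the identity can be approximated on sequences tending to zero at a logarithmic rate, with no control of the norms of the approximating operators. Brudnyi \cite{Br} connected the problem with Banach-valued function theory on the maximal ideal space.

We show that the bounded form of the problem has a negative answer. We obtain

\smallskip
-- failure of the bounded approximation property for $H^\infty$, with a polynomial lower bound (Theorem \ref{main}),

\smallskip
-- failure of the uniform approximation property for the disk algebra (Corollary \ref{uap}),

\smallskip
-- failure of the bounded approximation property for $H^\infty$ on balls and polydisks (Corollary \ref{domains}).

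\smallskip
\noindent Property (1) for $H^\infty$, where the norms are unrestricted, is not decided here.

Brudnyi and Kinzebulatov \cite{BK} treat a fibrewise bounded holomorphic function on a covering with deck group $G$ as an $\ell_\infty(G)$-valued object on the base, and study it on a fibrewise compactification. We apply the $\ell_\infty(G)$-valued view to a strip covering an annulus to reprove a known splitting of $H^\infty$ (Proposition \ref{sheets}). This splitting lets us build one finite family of functions that behaves differently on each sheet. On the $N$-th sheet the family is made of $n$-dimensional analytic random walks with $N$ steps, so that towards the ideal points of the fibre the $n$ coordinates move simultaneously. A finite rank operator may be assumed to read only finitely many sheets, but it must reproduce the family on all of them. We prove that this forces its norm to be at least $c\sqrt n$. The estimate responsible for this is Theorem \ref{pos}.

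\medskip

Integrals over tori are taken with respect to Haar probability measure and are also denoted by $\E$. A Fej\'er kernel on $\T^m$ is a product of one-dimensional Fej\'er kernels. The letter $C$ stands for absolute constants.

\section{Finite rank operators on $H^\infty$}

\subsection{}
Our main result is

\begin{theorem}\label{main}
There is $c>0$ such that for every $d\in\mathbb N$ one can find $F_1,\dots,F_d$ in the unit ball of $H^\infty$ with the following property. If $T$ is a bounded finite rank operator on $H^\infty$ and $\|TF_l-F_l\|\le c$ for all $l$, then
$$\|T\|\ge c\,d^{1/6}.$$
In particular, $H^\infty$ does not have the bounded approximation property.
\end{theorem}

\begin{corollary}\label{uap}
The disk algebra does not have the uniform approximation property.
\end{corollary}

\begin{corollary}\label{domains}
Let $X$ be a complex manifold such that $\Id_{\mathbb D}$ factors holomorphically through $X$ (e.g., a ball or a polydisk). Then $H^\infty(X)$ does not have the bounded approximation property.
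\end{corollary}

These three statements are proved in Section \ref{mainproof}.

\subsection{}
The next two propositions carry the problem from the disk to tori. The first is a form of Wojtaszczyk's theorem $H^\infty\cong\ell_\infty(H^\infty)$ \cite{W}. We obtain it from a covering, in the manner of \cite{BK}.

\begin{proposition}\label{sheets}
There are bounded operators $S:\ell_\infty(H^\infty)\to H^\infty$ and $R:H^\infty\to\ell_\infty(H^\infty)$ such that $RS=\Id$ and, for every $x=(x_N)_{N\ge1}$, the functions $S(x_1,\dots,x_N,0,\dots)$ converge weak$^*$ to $Sx$.
\end{proposition}

For $\nu\in\mathbb Z^m$ write $\nu>0$ if the last nonzero entry of $\nu$ is positive. Let $\A_m\subset C(\T^m)$ be the closed span of the characters $\zeta^\nu$, $\nu\ge0$ (cf.~\cite{HL}).

\begin{proposition}\label{lac}
Given $\varepsilon>0$ and finitely many $f\in\A_m$, there are linear contractions $I:\A_m\to H^\infty$ and $P:H^\infty\to\A_m$ with $\|PIf-f\|\le\varepsilon$ for these $f$.
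\end{proposition}

Both propositions are proved in Section \ref{mainproof}.

\subsection{}
Now we turn to kernels.

\begin{definition}
Let $\B\subset C(\T^m\times\T^{m'})$ be the closed span of the characters $\zeta^\nu\eta^{\nu'}$ with $\nu>0$ and $\nu'>0$. It is an algebra without unit. A measure or integrable function $k$ on $\T^m\times\T^{m'}$ is \emph{$\delta$-admissible} if $|\int\Phi k|\le\delta\|\Phi\|_\infty$ for all $\Phi\in\B$. It is \emph{admissible} if this holds with $\delta=0$.
\end{definition}

The kernel of an operator that maps $\A_{m'}$ into $\A_m$ is admissible.

Fix $n\in\mathbb N$. Write points of $\T^{nN}$ as $(\zeta_1,\dots,\zeta_N)$ with $\zeta_s=(\zeta_{s,1},\dots,\zeta_{s,n})\in\T^n$. The variables $\zeta_{s,a}$ are ordered first by $s$ and then by $a$. For $1\le a\le n$ put
\begin{equation}\label{walk}
f_{a,0}=0,\qquad f_{a,s+1}=f_{a,s}+\frac{1-|f_{a,s}|^2}{2\sqrt N}\,\zeta_{s+1,a},\qquad f_a^N:=f_{a,N}.
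\end{equation}
Then $f_a^N\in\A_{nN}$, and $|f_a^N|\le1$ because $x+(1-x^2)/2\le1$. The increments are orthogonal, so $\|f_a^N\|_2^2\ge\frac14(1-\|f_a^N\|_2^2)^2$. Hence
\begin{equation}\label{size}
\|f_a^N\|_2^2\ge 1/6.
\end{equation}
On $\T^{nN}\times\T^{nN'}$ define
$$\Gamma(\zeta,\eta):=\frac1n\sum_{a=1}^n\overline{f_a^N(\zeta)}\,f_a^{N'}(\eta).$$

\begin{theorem}\label{pos}
For all $n,N',M\ge1$ there is $N_0$ with the following property. If $N\ge N_0$ and $q$ is a continuous admissible function on $\T^{nN}\times\T^{nN'}$ with $0\le q\le M$ and $\int q\le1$, then
$$\Bigl|\int\Gamma q\Bigr|\le \frac{C}{\sqrt n}.$$
\end{theorem}

The proof occupies Section \ref{posproof}. To remove positivity we use

\begin{proposition}\label{corr}
Let $0<\delta\le1\le M$, and let $q$ be a $\delta$-admissible function on $\T^m\times\T^{m'}$ with $0\le q\le M$ and $\int q\le1$. Then there is a continuous admissible $q'$ such that
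$$0\le q'\le CM^2\delta^{-3/2},\qquad \int q'\le17,\qquad \|q-q'\|_1\le52\sqrt\delta .$$
\end{proposition}

Let $J:=n^2$. Regard $\T^{nNJ}\times\T^{nN'J}$ as the product of $J$ copies of $\T^{nN}\times\T^{nN'}$, the variables of each copy preceding those of the next. Let $\Gamma_t$ be the function $\Gamma$ of the $t$-th copy, and $\Gamma_*:=J^{-1}\sum_{t=1}^J\Gamma_t$.

\begin{theorem}\label{cplx}
For all $n,N',M\ge1$ there is $N_0$ with the following property. If $N\ge N_0$ and $k$ is a complex admissible function on $\T^{nNJ}\times\T^{nN'J}$ with $|k|\le M$ and $\|k\|_1\le1$, then
$$\Bigl|\int\Gamma_*k\Bigr|\le \frac{C}{\sqrt n}.$$
\end{theorem}

For Proposition \ref{corr} and Theorem \ref{cplx} see Section \ref{cplxproof}.

\section{Examples}

\begin{example}
Let $N=N'$ and $q(\zeta,\eta)=\K(\zeta\bar\eta)$, where $\K$ is a Fej\'er kernel. This $q$ is nonnegative and admissible, and $\int\Gamma q\to\|f_1^N\|_2^2\ge1/6$ as the degree of $\K$ grows. So Theorem \ref{pos} needs the assumption that $N$ is large compared with $N'$ and $M$.
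\end{example}

\begin{example}
Let $N'=1$ and $q=\prod_{a=1}^n\bigl(1+\Real(\bar\eta_af_a^N(\zeta))\bigr)$. Then $0\le q\le2^n$, $\int q=1$ and $\int\Gamma q\ge1/24$ for every $N$. If the variables $\zeta_{s,a}$ were ordered first by $a$, this kernel would be admissible. Thus Theorem \ref{pos} depends on the interlacing of the $n$ walks.
\end{example}

\section{Comments}

\subsection{What remains open}
By Theorem \ref{main}, either $H^\infty$ fails the approximation property, or it is a dual space that has this property but not its bounded form. Our argument does not decide between these cases, since it uses the norm of $T$ on a set of functions that is not compact. The best exponent in Theorem \ref{main} is at most $1/2$, because every $d$-dimensional subspace admits a projection of norm at most $\sqrt d$.

\subsection{Sources of the arguments}
Testing operators against a trace goes back to Enflo \cite{E}. The walks \eqref{walk} are discrete forms of the holomorphic Brownian martingales of Varopoulos \cite{V}. Lemma \ref{hardy} is a weighted variant of Garling's inequality for Hardy martingales \cite{G}. Lemma \ref{hell} uses Hellinger affinities as in Kakutani \cite{K}. Proposition \ref{corr} combines a separation argument familiar from uniform algebras with the proof of Kolmogorov's weak type inequality. Proposition \ref{lac} is the classical transference by Riesz products.

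\section{Proofs: Preliminaries}

\subsection{Hardy martingales}
Let $\E_i$ denote integration in all variables of $\T^m$ after the $i$-th. Let $g$ be a $\mathbb C^r$-valued function with components in $\A_m$, and let $|\cdot|$ be the Euclidean norm. Put
$$g_i:=\E_ig,\qquad g_i':=\E_i[g\bar\zeta_{i+1}].$$
As a function of $\zeta_{i+1}$, $g_{i+1}$ lies in the disk algebra, with value $g_i$ and derivative $g_i'$ at the origin. By subharmonicity,
\begin{equation}\label{sub}
|g_i|^{1/2}\le\E_i|g|^{1/2}.
\end{equation}

\begin{lemma}\label{hardy}
Suppose $|g|=\varphi\psi$ with bounded $\varphi,\psi\ge0$. For $0\le i<m$ let $b_i\in\{0,1\}$ depend on the first $i$ variables. Then
$$\sum_i\E\bigl[b_i|g_i'|\bigr]\le9\,\|\psi\|_2\Bigl(\sum_i\E\bigl[b_i(\E_i\varphi)^2\bigr]\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
First let $h\not\equiv0$ be a $\mathbb C^r$-valued function in the disk algebra, and $\mu:=\int_\T|h|^{1/2}$. We claim that
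\begin{equation}\label{step}
|h'(0)|\le6\mu\bigl(\mu^2-|h(0)|\bigr)^{1/2}.
\end{equation}
Write $h=BF^4$, where $F$ is a scalar outer function and $B$ is holomorphic with $|B|=1$ a.e.\ on $\T$. Set $x:=|F(0)|^2\le\mu$ and $y:=|B(0)|$. By Parseval's identity, $|F'(0)|^2\le\mu-x$ and $|B'(0)|^2\le2(1-y)$. Therefore
$$|h'(0)|\le x^2\sqrt{2(1-y)}+4x^{3/2}\sqrt{\mu-x}.$$
Since $\mu^2-|h(0)|=(\mu^2-x^2)+(1-y)x^2$, this gives \eqref{step}.

Now put $\mu_i:=\E_i|g_{i+1}|^{1/2}$ and $\Lambda_i:=\sum_{l<i}b_l\mu_l^2$. By the Cauchy--Schwarz inequality in $\mathbb R^2$ and by \eqref{step},
\begin{align*}
\E_i\bigl[|g_{i+1}|^{1/2}\Lambda_{i+1}^{1/2}\bigr]&=\mu_i(\Lambda_i+b_i\mu_i^2)^{1/2}\\
&\ge|g_i|^{1/2}\Lambda_i^{1/2}+b_i\mu_i(\mu_i^2-|g_i|)^{1/2}\ge|g_i|^{1/2}\Lambda_i^{1/2}+\tfrac16b_i|g_i'|.
\end{align*}
Hence the sum to be estimated is at most $6\,\E[|g|^{1/2}\Lambda_m^{1/2}]$. Let $\psi^*:=\max_i\E_i\psi$. By \eqref{sub}, $\mu_i^2\le(\E_i|g|^{1/2})^2\le\psi^*\,\E_i\varphi$. So
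$$\E\bigl[|g|^{1/2}\Lambda_m^{1/2}\bigr]\le\bigl(\E[\psi\psi^*]\bigr)^{1/2}\Bigl(\E\Bigl[\varphi\sum_ib_i\E_i\varphi\Bigr]\Bigr)^{1/2}.$$
The last expectation equals $\sum_i\E[b_i(\E_i\varphi)^2]$, and $\|\psi^*\|_2\le2\|\psi\|_2$ by Doob's inequality.
\end{proof}

\subsection{Hellinger affinities}

\begin{lemma}\label{bary}
Let $\phi,\phi'$ be probability densities on $\T^r$. Assume that $r=1$, or that $\|\phi\|_2^2,\|\phi'\|_2^2\le2$. Then their barycentres satisfy
$$\Bigl|\int\xi\phi(\xi)\,d\xi-\int\xi\phi'(\xi)\,d\xi\Bigr|^2\le16\Bigl(1-\int\sqrt{\phi\phi'}\Bigr).$$
\end{lemma}

\begin{proof}
Let $\ell(\xi)=\langle\xi,v\rangle$ with $v$ a unit vector. If $r=1$, then $|\ell|=1$. In general $\int|\ell|^4\le2$. In both cases $\int|\ell|^2\phi\le2$, and likewise for $\phi'$. Hence
$$\Bigl|\int\ell(\phi-\phi')\Bigr|^2\le\int|\ell|^2(\sqrt\phi+\sqrt{\phi'})^2\int(\sqrt\phi-\sqrt{\phi'})^2\le8\cdot2\Bigl(1-\int\sqrt{\phi\phi'}\Bigr).\qedhere$$
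\end{proof}

\begin{lemma}\label{hell}
Let $(u_i)_{i=0}^m$ and $(v_i)_{i=0}^m$ be martingales of mean $1$ with respect to conditional expectations $\E_i$, bounded above and away from zero. Put $\rho_i:=\E_i\sqrt{u_{i+1}v_{i+1}/(u_iv_i)}\le1$.

{\rm(a)} We have $\sum_{i<m}\E\bigl[\sqrt{u_iv_i}\,(1-\rho_i)\bigr]\le1$.

{\rm(b)} If $v\equiv1$ and $\alpha_i:=\E_i\sqrt{u_m/u_i}$, then $\sum_{i<m}\E\bigl[u_i(1-\rho_i)\alpha_i^3\bigr]\le1$.
\end{lemma}

\begin{proof}
(a) The $i$-th term equals $\E\sqrt{u_iv_i}-\E\sqrt{u_{i+1}v_{i+1}}$.

(b) Let $\Pi_i:=\prod_{i\le l<m}\rho_l$ and $U:=u_m/u_i$. Successive conditioning gives $\E_i[\sqrt U/\Pi_i]=1$. Since $\sqrt U=(\sqrt U/\Pi_i)^{1/3}(U\Pi_i)^{1/3}$, H\"older's inequality yields $\alpha_i^3\le\E_i[U\Pi_i]$. So the sum is at most
$$\E\Bigl[u_m\sum_i(1-\rho_i)\Pi_i\Bigr]\le\E\Bigl[u_m\sum_i(\Pi_{i+1}-\Pi_i)\Bigr]\le1.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{pos}}\label{posproof}

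\subsection{Reductions}
Choose a Fej\'er kernel $\K$ on $\T^{nN'}$, depending only on $n$ and $N'$, with $\|\K*f_a^{N'}-f_a^{N'}\|\le n^{-1/2}$ for all $a$. Convolving $q$ with $\K$ in $\eta$ changes $\int\Gamma q$ by at most $n^{-1/2}$. Replacing $q$ next by $1+\frac12(q-\int q)$ halves $\int\Gamma q$, because $\int\Gamma=0$. Both operations preserve admissibility. So we may assume that
$$\int q=1,\qquad \tfrac12\le q\le M+1,$$
and that each $q(\zeta,\cdot)$ lies in the span of $D$ fixed characters, where $D=D(n,N')$.

Put $L:=nN'$ and list the scalar variables of $\T^{nN'}$ in order as $\eta_1,\dots,\eta_L$. Let $a(j)\in\{1,\dots,n\}$ be congruent to $j+1$ modulo $n$. Let $\E_{s,j}$ denote integration in $\zeta_{s+1},\dots,\zeta_N$ and $\eta_{j+1},\dots,\eta_L$, and set $q_{s,j}:=\E_{s,j}q$. For $0\le s<N$ and $0\le j<L$ define
$$w_{s,j}:=\E_{s,j}\bigl[q\,\bar\zeta_{s+1,a(j)}\,\eta_{j+1}\bigr].$$
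The coefficient of each increment in \eqref{walk} depends only on earlier variables. Hence
$$\Bigl|\int\Gamma q\Bigr|\le\frac1{4n\sqrt{NN'}}\sum_{s,j}\E|w_{s,j}|=\frac1{4\sqrt{nNL}}\sum_{s,j}\E|w_{s,j}|.$$
It remains to prove that for large $N$
\begin{equation}\label{goal}
\sum_{s,j}\E|w_{s,j}|\le C\sqrt{NL}.
\end{equation}

We use the quantities
$$Y_{s,j}:=\frac{\E_{s,j}[q\eta_{j+1}]}{q_{s,j}}\in\mathbb C,\quad X_{s,j}:=\frac{\E_{s,j}[q\zeta_{s+1}]}{q_{s,j}}\in\mathbb C^n,\quad \alpha_{s,j}:=\E_{s,j}\sqrt{\frac{q_{N,j}}{q_{s,j}}}.$$
Here $Y_{s,j}$ is the barycentre of the density $q_{s,j+1}/q_{s,j}$ in the variable $\eta_{j+1}$, so $|Y_{s,j}|\le1$. Likewise $X_{s,j}$ is the barycentre of the density $q_{s+1,j}/q_{s,j}$ in the variable $\zeta_{s+1}$.

Let $\sigma_s^2:=\E_{s,0}|q_{s+1,L}-q_{s,L}|^2$, a function of $\zeta_1,\dots,\zeta_s$. Let $\Omega_s$ be the event $\sigma_s^2\le1/(4D)$. We split the sum in \eqref{goal} into three parts.

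\subsection{The complement of $\Omega_s$}
By orthogonality, $\sum_s\E\sigma_s^2\le\E q^2\le M+1$. Since $|w_{s,j}|\le M+1$, Chebyshev's inequality gives
\begin{equation}\label{part0}
\sum_{s,j}\E\bigl[1_{\Omega_s^c}|w_{s,j}|\bigr]\le4D(M+1)^2L.
\end{equation}

On $\Omega_s$ we have $\int|q_{s+1,j}-q_{s,j}|^2d\zeta_{s+1}\le D\sigma_s^2\le1/4$ for all $j\le L$ and all $\eta$. Indeed, on the span of $D$ characters the sup-norm is at most $\sqrt D$ times the $L^2$-norm. As $q_{s,j}\ge1/2$, it follows that
\begin{equation}\label{good}
\int(q_{s+1,j}/q_{s,j})^2\,d\zeta_{s+1}\le2\qquad\text{on }\Omega_s.
\end{equation}

\subsection{The region $\alpha_{s,j}\le1/2$}
Fix $j$ and $\eta_1,\dots,\eta_j$. By admissibility, $g:=\E_{N,j}[q\eta_{j+1}]=q_{N,j}Y_{N,j}$ belongs to $\A_{nN}$ as a function of $\zeta$. We have $|g|=\varphi\psi$ with
$$\psi:=\sqrt{q_{N,j}},\qquad\varphi:=\psi\,|Y_{N,j}|.$$
Put $\psi_s:=\E_{s,j}\psi=\alpha_{s,j}\sqrt{q_{s,j}}$, $\varphi_s:=\E_{s,j}\varphi$, and
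$$\chi_{s,j}:=\E_{s,j}\bigl[\psi\,|Y_{N,j}-Y_{s,j}|\bigr].$$
By \eqref{sub} and the Cauchy--Schwarz inequality,
$$\sqrt{q_{s,j}}\,|Y_{s,j}|^{1/2}\le\E_{s,j}\bigl[\psi|Y_{N,j}|^{1/2}\bigr]\le\psi_s|Y_{s,j}|^{1/2}+(\psi_s\chi_{s,j})^{1/2}.$$
This gives $(1-\alpha_{s,j})^2\psi_s|Y_{s,j}|\le\alpha_{s,j}^2\chi_{s,j}$. Consequently,
\begin{equation}\label{dev}
\varphi_s\le\chi_{s,j}+\psi_s|Y_{s,j}|\le2\chi_{s,j}\qquad\text{if }\alpha_{s,j}\le1/2.
\end{equation}
Also $\chi_{s,j}^2\le\E_{s,j}\bigl[\sqrt{q_{s,j}q_{N,j}}\,|Y_{N,j}-Y_{s,j}|^2\bigr]$. Apply Lemma \ref{bary} with $r=1$, and Lemma \ref{hell}(a) to the martingales $j\mapsto q_{N,j}$ and $j\mapsto q_{s,j}$. We obtain
\begin{equation}\label{fw}
\sum_j\E\chi_{s,j}^2\le16\qquad\text{for every }s.
\end{equation}

Now apply Lemma \ref{hardy} to $g$ on the $nN$ scalar variables. If $\zeta_{s+1,a(j)}$ is the $(i+1)$-th variable, take $b_i$ to be the indicator of $\{\alpha_{s,j}\le1/2\}$ and write $\tilde\varphi_s:=\E_i\varphi$. Take all other $b_i$ equal to $0$. For such a pair $i,s$ we have $w_{s,j}=\E_{s,j}g_i'$. The differences $\tilde\varphi_s-\varphi_s$ are orthogonal, so
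$$\sum_s\E(\tilde\varphi_s-\varphi_s)^2\le\E\varphi^2\le1,$$
where $\E$ includes integration in $\eta$. Integrate the inequality of Lemma \ref{hardy} in $\eta$, sum over $j$, and use the Cauchy--Schwarz inequality with $\E\psi^2=1$. By \eqref{dev} and \eqref{fw},
\begin{equation}\label{part1}
\sum_{s,j}\E\bigl[1_{\{\alpha_{s,j}\le1/2\}}|w_{s,j}|\bigr]\le9\sqrt L\,\Bigl(8\sum_{s,j}\E\chi_{s,j}^2+2L\Bigr)^{1/2}\le9\sqrt{L(128N+2L)}.
\end{equation}

\subsection{The region $\alpha_{s,j}>1/2$}
Fix $s$ and a point $(\zeta_1,\dots,\zeta_s)\in\Omega_s$. By admissibility, the components of $G:=\E_{s,L}[q\zeta_{s+1}]=q_{s,L}X_{s,L}$ belong to $\A_L$ as functions of $\eta$. Since $q$ is real, the $a(j)$-th component of $G_j'$ is $\overline{w_{s,j}}$. Now $|G|=\varphi\psi$ with
$$\psi:=\sqrt{q_{s,L}},\qquad\varphi:=\psi\,|X_{s,L}|.$$
By the triangle and Cauchy--Schwarz inequalities,
\begin{equation}\label{split}
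(\E_{s,j}\varphi)^2\le2\,\E_{s,j}\bigl[\sqrt{q_{s,j}q_{s,L}}\,|X_{s,L}-X_{s,j}|^2\bigr]+2q_{s,j}|X_{s,j}|^2.
\end{equation}

By \eqref{good}, Lemma \ref{bary} applies on $\Omega_s$ with $r=n$. Lemma \ref{hell}(a) for the martingales $s\mapsto q_{s,L}$ and $s\mapsto q_{s,j}$ gives, for every $j$,
$$\sum_s\E\bigl[1_{\Omega_s}\sqrt{q_{s,j}q_{s,L}}\,|X_{s,L}-X_{s,j}|^2\bigr]\le16.$$
Compare $q_{s+1,j}/q_{s,j}$ also with the density $1$, whose barycentre is $0$. Lemma \ref{hell}(b) for $s\mapsto q_{s,j}$ gives
$$\sum_s\E\bigl[1_{\Omega_s}q_{s,j}|X_{s,j}|^2\alpha_{s,j}^3\bigr]\le16.$$
Thus for each $j$ the right side of \eqref{split}, restricted to $\Omega_s\cap\{\alpha_{s,j}>1/2\}$ and summed over $s$, has mean at most $32+256=288$.

Apply Lemma \ref{hardy} to $G$, with $b_j$ the indicator of $\{\alpha_{s,j}>1/2\}$. Integrate over $\Omega_s$ and sum over $s$. As before, the Cauchy--Schwarz inequality yields
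\begin{equation}\label{part2}
\sum_{s,j}\E\bigl[1_{\Omega_s}1_{\{\alpha_{s,j}>1/2\}}|w_{s,j}|\bigr]\le9\sqrt{288NL}.
\end{equation}

Since $L$, $D$ and $M$ do not depend on $N$, estimates \eqref{part0}, \eqref{part1} and \eqref{part2} imply \eqref{goal} for large $N$. This proves the theorem.\qed

\section{Proofs of Proposition \ref{corr} and Theorem \ref{cplx}}\label{cplxproof}

\subsection{Proof of Proposition \ref{corr}}
(1) Let $\mathcal P$ be the weak$^*$ closed cone of nonnegative admissible measures. We show that some $p\in\mathcal P$ satisfies $\|q-p\|\le15\sqrt\delta$.

Suppose not. Separating $\mathcal P$ from the closed ball of this radius about $q$, we find a real continuous $f$ with
$$\|f\|_\infty=1,\qquad\int f\,dp\le0\ \text{ for all }p\in\mathcal P,\qquad\int fq>15\sqrt\delta.$$
Put $h:=f-\sqrt\delta$. There is $\Phi\in\B$ with $\Real\Phi>h$. For otherwise we could separate the subspace $\Real\B$ from the open convex set of continuous functions greater than $h$. This would give a nonzero $p\in\mathcal P$ with $\int h\,dp\ge0$, and then $\int f\,dp>0$.

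Let $\gamma:=\sqrt\delta/4$. Since $-2\le h\le1$, we have $\Real(1+\gamma\Phi)\ge1+\gamma h\ge1/2$. By Runge's theorem the function
$$\Phi_1:=\frac{\Phi}{1+\gamma\Phi}=\frac1\gamma\Bigl(1-\frac1{1+\gamma\Phi}\Bigr)$$
belongs to $\B$. Moreover, $\|\Phi_1\|_\infty\le3/\gamma$ and $\Real\Phi_1\ge h/(1+\gamma h)\ge h-8\gamma$. Hence $\int fq\le\sqrt\delta+8\gamma+3\delta/\gamma=15\sqrt\delta$, a contradiction.

(2) Convolving $p$ with a Fej\'er kernel of high degree, we get a nonnegative admissible trigonometric polynomial $q_1$ with $\|q-q_1\|_1\le16\sqrt\delta$. Its mean $\mu$ is at most $17$.

Since $q_1$ is real and admissible, its spectrum lies in $\mathcal S\cup(-\mathcal S)$, where $\mathcal S:=\{(\nu,\nu'):\nu\ge0,\ \nu'\le0\}$. So $q_1=\Real\Psi$ for a polynomial $\Psi$ with spectrum in $\mathcal S$ and mean $\mu$. Continuous functions with spectrum in $\mathcal S$ form an algebra. The mean is multiplicative on this algebra, and real parts of its elements are admissible.

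For $K>0$ the function $\Psi_K:=K\Psi/(K+\Psi)$ lies in this algebra, has mean at most $\mu$, and satisfies
$$|\Psi_K|\le K,\qquad\Real\Psi_K\ge\frac{K|\Psi|^2}{|K+\Psi|^2},\qquad|\Psi-\Psi_K|\le\frac{|\Psi|^2}K.$$
The second inequality, with $\tau$ in place of $K$, shows that the set $\{|\Psi|>\tau\}$ has measure at most $4\mu/\tau\le68/\tau$. Take $\tau:=68M/\sqrt\delta$, $K:=\tau^2/\sqrt\delta$ and $q':=\Real\Psi_K$. Then
$$\int(q_1-q')_+\le\frac{\tau^2}K+\int_{\{|\Psi|>\tau\}}q_1\le\sqrt\delta+16\sqrt\delta+\frac{68M}\tau=18\sqrt\delta.$$
As $\int q'\le\int q_1$, we get $\|q_1-q'\|_1\le36\sqrt\delta$. The proposition follows.\qed

\subsection{Proof of Theorem \ref{cplx}}
Let $\theta_t$, $0\le t\le J$, be the conditional expectation of $\operatorname{sgn}k$ given the first $t$ copies, with respect to the measure $|k|$. Put $\delta_t:=\int|\theta_t-\theta_{t-1}|\,|k|$. Martingale differences are orthogonal and $\|k\|_1\le1$, so
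\begin{equation}\label{energy}
\sum_{t=1}^J\delta_t^2\le1.
\end{equation}

Fix $t\ge1$ and a measurable function $v$ of the first $t-1$ copies with $0\le v\le1$. Let $q_v$ be the integral of $v|\theta_{t-1}||k|$ over all copies except the $t$-th. Then $0\le q_v\le M$ and $\int q_v\le1$.

We claim that $q_v$ is $\delta_t$-admissible. Let $\Phi$ belong to the algebra $\B$ of the $t$-th copy. Its product with any character of the earlier copies lies in the algebra $\B$ of the whole product. Hence $\int F\Phi k=0$ for every bounded measurable function $F$ of the earlier copies. That is, $\int F\Phi\theta_t|k|=0$. Taking $F:=v\,\overline{\operatorname{sgn}\theta_{t-1}}$, we obtain
$$\Bigl|\int\Phi q_v\Bigr|=\Bigl|\int F\Phi(\theta_{t-1}-\theta_t)|k|\Bigr|\le\delta_t\|\Phi\|_\infty,$$
as claimed.

Apply Proposition \ref{corr} to $q_v$ with $\delta=\max(\delta_t,1/n)$. The resulting $q'$ is bounded by $CM^2n^{3/2}$. So Theorem \ref{pos} applies to $q'/17$ once $N\ge N_0(n,N',M)$. Since $|\Gamma|\le1$,
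$$\Bigl|\int\Gamma q_v\Bigr|\le C\bigl(n^{-1/2}+\sqrt{\delta_t}\bigr).$$
Write $\operatorname{sgn}\theta_{t-1}=v_1-v_2+iv_3-iv_4$ with $0\le v_l\le1$. Then
$$\Bigl|\int\Gamma_tk\Bigr|=\Bigl|\int\Gamma_t\theta_t|k|\Bigr|\le\delta_t+\sum_{l=1}^4\Bigl|\int\Gamma q_{v_l}\Bigr|\le C\bigl(n^{-1/2}+\sqrt{\delta_t}\bigr).$$
By \eqref{energy}, the average of $\sqrt{\delta_t}$ over $t$ is at most $J^{-1/4}=n^{-1/2}$. This completes the proof.\qed

\section{Proofs of Propositions \ref{sheets}, \ref{lac}, Theorem \ref{main} and its corollaries}\label{mainproof}

\subsection{Proof of Proposition \ref{sheets}}
The map $p(z)=e^{2\pi iz}$ exhibits the strip $\Sigma=\{|\operatorname{Im}z|<1\}$ as a covering of the annulus $U=\{e^{-2\pi}<|w|<e^{2\pi}\}$ with deck group $\mathbb Z$. Let $\beta(z):=e^{-\pi z^2/8}$. By Poisson summation,
$$\vartheta(z):=\sum_{l\in\mathbb Z}\beta(z+l)^2=2\sum_{l\in\mathbb Z}e^{-4\pi l^2}e^{2\pi ilz},$$
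so $|\vartheta|\ge1$ on $\Sigma$. For a positive integer $\kappa$ define operators $S_0:\ell_\infty(H^\infty(U))\to H^\infty(\Sigma)$ and $R_0:H^\infty(\Sigma)\to\ell_\infty(H^\infty(U))$ by
\begin{align*}
(S_0x)(z)&:=\sum_{N\ge1}\beta(z-\kappa N)\,x_N(p(z)),\\
(R_0f)_N(p(z))&:=\frac1{\vartheta(z)}\sum_{l\in\mathbb Z}\beta(z+l-\kappa N)f(z+l).
\end{align*}
Both are bounded. For $z\in\Sigma$ and real $y$ we have $\sum_l|\beta(z+l)\beta(z+l-y)|\le Ce^{-\pi y^2/16}$. Hence $\|R_0S_0-\Id\|<1$ if $\kappa$ is large.

Identify $H^\infty$ with $H^\infty(\Sigma)$ by a conformal map. Identify it also with the subspace of $H^\infty(U)$ of functions with no negative Laurent coefficients. The Laurent projection $\pi_+$ onto this subspace is bounded. Let $S$ be the restriction of $S_0$ to sequences from the subspace, and $R:=\pi_+(R_0S_0)^{-1}R_0$, with $\pi_+$ acting coordinatewise. Then $RS=\Id$. The partial sums of the series for $Sx$ converge boundedly and pointwise, hence weak$^*$.\qed

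\subsection{Proof of Proposition \ref{lac}}
Let $\K$ be the Fej\'er kernel on $\T^m$ with spectrum $[-D,D]^m\cap\mathbb Z^m$. Let $e(z):=(z^{k_1},\dots,z^{k_m})$, where $k_i:=(2D+1)^i$. On the spectrum of $\K$ the map $\nu\mapsto\sum\nu_ik_i$ is injective, and it is nonnegative exactly when $\nu\ge0$. Put
$$If:=(\K*f)\circ e,\qquad Ph(\zeta):=\int_\T h(z)\,\K\bigl(\zeta\,\overline{e(z)}\bigr)\,dz.$$
Then $I$ maps $\A_m$ to $H^\infty$ and $P$ maps $H^\infty$ to $\A_m$. Both are contractions, since the weight defining $P$ is nonnegative with integral $1$. Finally, $PIf=\K*\K*f\to f$ as $D\to\infty$.\qed

\subsection{Proof of Theorem \ref{main}}
It suffices to treat $d=nJ=n^3$. For each $N$ let $f_1^N,\dots,f_d^N\in\A_{nNJ}$ now denote the functions \eqref{walk} of all $J$ copies, enumerated in the same way for all $N$. By Proposition \ref{lac} choose contractions $I_N,P_N$ with $\|P_NI_Nf_l^N-f_l^N\|\le0.01$ for all $l$. Define
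$$F_l:=S\bigl((I_Nf_l^N)_{N\ge1}\bigr),\qquad 1\le l\le d.$$
Then $\|F_l\|\le\|S\|$. Suppose that $T$ has finite rank and $\|TF_l-F_l\|\le0.01/\|R\|$ for all $l$. We show that $\|T\|\ge\sqrt n/C$. The theorem then follows on dividing the $F_l$ by $\|S\|$.

(1) \emph{Reduction to finitely many sheets.} The principle of local reflexivity \cite{JRZ} states that for finite-dimensional subspaces $E\subset X^{**}$ and $F\subset X^*$ there is an operator $u:E\to X$ with $\|u\|\le2$ and $f(ue)=e(f)$ for all $e\in E$, $f\in F$. Apply it to the predual $X=L^1/H_0^1$ of $H^\infty$, with $E$ the range of $T^*$ and $F$ the span of the $F_l$. Write $T=\sum e_i\otimes y_i$ with $e_i\in E$, and replace it by $\sum ue_i\otimes y_i$. This at most doubles the norm and does not change the $TF_l$. So we may assume that $T$ is weak$^*$ continuous.

By Proposition \ref{sheets} there is then $N_1$ such that
$$\bigl\|TF_l-TS(I_1f_l^1,\dots,I_{N_1}f_l^{N_1},0,\dots)\bigr\|\le0.01/\|R\|\qquad\text{for all }l.$$
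Let $Z$ be the disjoint union of the tori $\T^{nN'J}$, $N'\le N_1$. Let $\mathcal X\subset C(Z)$ be the direct sum of the algebras $\A_{nN'J}$, and $\mathbf f_l:=(f_l^1,\dots,f_l^{N_1})\in\mathcal X$. For every $N$ define $T_N:\mathcal X\to\A_{nNJ}$ by
$$T_Nx:=P_N\Bigl[\bigl(RTS(I_1x_1,\dots,I_{N_1}x_{N_1},0,\dots)\bigr)_N\Bigr].$$
Then
\begin{equation}\label{near}
\|T_N\|\le\lambda:=\|R\|\,\|S\|\,\|T\|,\qquad\|T_N\mathbf f_l-f_l^N\|\le0.03.
\end{equation}
In particular $\lambda\ge1/3$, by \eqref{size}.

(2) \emph{The kernel.} On $C(\T^{nNJ}\times Z)$ consider the norm
$$\|\Phi\|_*:=\int\max_{\eta\in Z}|\Phi(\zeta,\eta)|\,d\zeta.$$
The functional $\sum h_i\otimes x_i\mapsto\sum\int h_i\,T_Nx_i$ on $C(\T^{nNJ})\otimes\mathcal X$ is bounded by $\lambda\|\cdot\|_*$. By the Hahn--Banach theorem it extends to a measure with the same bound.

On each component of $Z$ choose a Fej\'er kernel, independently of $N$, so that the resulting convolution operator $\K$ satisfies $\|\K\mathbf f_l-\mathbf f_l\|\le0.01/\lambda$ for all $l$. Convolve the measure in $\eta$ with these kernels. Since $\|\K\Phi\|_*$ is at most a constant multiple of $\|\Phi\|_1$, the result has a bounded density $k$, and
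$$|k|\le M,\qquad\|k\|_1\le\lambda,\qquad\int h(\zeta)x(\eta)k=\int h\,T_N\K x\quad(x\in\mathcal X).$$
Here $M\ge1$ does not depend on $N$. Because $T_N$ takes values in $\A_{nNJ}$, the restriction $k_{N'}$ of $k$ to $\T^{nNJ}\times\T^{nN'J}$ is admissible for each $N'\le N_1$.

(3) \emph{The trace.} By \eqref{size} and \eqref{near},
$$\Real\sum_{N'\le N_1}\int\Gamma_*k_{N'}=\Real\frac1d\sum_{l=1}^d\int\overline{f_l^N}\;T_N\K\mathbf f_l\ge\frac16-0.04>\frac18.$$
On the other hand, the function $k_{N'}/(\|k_{N'}\|_1+1/N_1)$ has $L^1$-norm at most $1$ and is bounded by $MN_1$. For $N$ large, Theorem \ref{cplx} applies to it for every $N'\le N_1$. Thus
$$\frac18\le\frac C{\sqrt n}\sum_{N'\le N_1}\Bigl(\|k_{N'}\|_1+\frac1{N_1}\Bigr)\le\frac{C(\lambda+1)}{\sqrt n}\le\frac{4C\lambda}{\sqrt n}.$$
As $\|R\|$ and $\|S\|$ are absolute constants, $\|T\|\ge\sqrt n/C=d^{1/6}/C$. The theorem is proved.\qed

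\subsection{Proofs of Corollaries \ref{uap} and \ref{domains}}
Suppose the disk algebra has the uniform approximation property with data $\lambda$, $r$, where we may take $r$ increasing. Let $F_1,\dots,F_d$ be as in Theorem \ref{main}. For $0<\rho<1$ choose an operator $T_\rho$ on the disk algebra, of norm at most $\lambda$ and rank at most $r(d)$, that fixes the functions $F_l(\rho\,\cdot)$. For $f\in H^\infty$ let $Tf$ be the pointwise limit of $T_\rho[f(\rho\,\cdot)]$ along an ultrafilter tending to $1$.

Then $\|T\|\le\lambda$ and $TF_l=F_l$. Also $T$ has rank at most $r(d)$, since all determinants $\det\bigl(Tf_i(z_j)\bigr)$ of order $r(d)+1$ vanish. For large $d$ this contradicts Theorem \ref{main}, which proves Corollary \ref{uap}.

In the setting of Corollary \ref{domains}, composition with the two given maps exhibits $H^\infty$ as a complemented subspace of $H^\infty(X)$. The bounded approximation property passes to complemented subspaces, so $H^\infty(X)$ cannot have it.\qed

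\begin{thebibliography}{JRZ}

\bibitem[Bo]{Bo} S.~V.~Bochkarev, Existence of a basis in the space of functions analytic in the disk, and some properties of Franklin's system, Mat. Sb. 95 (1974).

\bibitem[BR]{BR} J.~Bourgain and O.~Reinov, On the approximation properties for the space $H^\infty$, Math. Nachr. 122 (1985).

\bibitem[Br]{Br} A.~Brudnyi, Banach-valued holomorphic functions on the maximal ideal space of $H^\infty$, Invent. Math. 193 (2013).

\bibitem[BK]{BK} A.~Brudnyi and D.~Kinzebulatov, Towards Oka-Cartan theory for algebras of holomorphic functions on coverings of Stein manifolds II, arXiv preprint, 2012.

\bibitem[C]{C} P.~G.~Casazza, Approximation properties, in: Handbook of the Geometry of Banach Spaces I, North-Holland, 2001.

\bibitem[E]{E} P.~Enflo, A counterexample to the approximation problem in Banach spaces, Acta Math. 130 (1973).

\bibitem[G]{G} D.~J.~H.~Garling, On martingales with values in a complex Banach space, Math. Proc. Cambridge Philos. Soc. 104 (1988).

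\bibitem[HL]{HL} H.~Helson and D.~Lowdenslager, Prediction theory and Fourier series in several variables, Acta Math. 99 (1958).

\bibitem[JRZ]{JRZ} W.~B.~Johnson, H.~P.~Rosenthal and M.~Zippin, On bases, finite dimensional decompositions and weaker structures in Banach spaces, Israel J. Math. 9 (1971).

\bibitem[J]{J} P.~W.~Jones, BMO and the Banach space approximation problem, Amer. J. Math. 107 (1985).

\bibitem[K]{K} S.~Kakutani, On equivalence of infinite product measures, Ann. of Math. 49 (1948).

\bibitem[LT]{LT} J.~Lindenstrauss and L.~Tzafriri, Classical Banach Spaces I, Springer, 1977.

\bibitem[P]{P} A.~Pe\l czy\'nski, Banach Spaces of Analytic Functions and Absolutely Summing Operators, CBMS 30, Amer. Math. Soc., 1977.

\bibitem[S]{S} A.~Szankowski, $B(H)$ does not have the approximation property, Acta Math. 147 (1981).

\bibitem[V]{V} N.~Th.~Varopoulos, The Helson--Szeg\H o theorem and $A_p$-functions for Brownian motion and several variables, J. Funct. Anal. 39 (1980).

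\bibitem[W]{W} P.~Wojtaszczyk, Decompositions of $H^p$ spaces, Duke Math. J. 46 (1979).

\end{thebibliography}

\end{document}
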